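\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\cdim}{\dim_{\rm c}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\gam}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\renewcommand{\phi}{\varphi}
\newcommand{\sub}{\subset}
\newcommand{\tsum}{\textstyle\sum}

\begin{document}

\title{Topological dimension, convexity, and Lipschitz extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

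\maketitle


\section{Introduction}

A metric space $Y$ is an \emph{absolute Lipschitz retract} if there is a
constant $C$ such that every $\lam$-Lipschitz map from a subset of any metric
space $X$ into $Y$ extends to a $C\lam$-Lipschitz map on $X$. Metric trees
and finite-dimensional normed spaces are the classical examples; Hilbert
space is not one. Lang and Schlichenmaier~\cite[Thm.~1.5]{LS} proved that a
complete space of Nagata dimension at most $n$ is an absolute Lipschitz
retract as soon as it is Lipschitz $m$-connected for $m = 0,\dots,n$.
The Nagata dimension requires coverings that are controlled uniformly over
all locations and scales, and this is by far the harder of the two hypotheses
to verify. One would like to use the ordinary topological dimension instead.

In this paper we show that this is possible whenever the distance functions
of $Y$ are convex, and that it is impossible in general. The positive result,
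Theorem~\ref{Thm:ext}, involves no curvature condition, no local compactness,
and no uniqueness or continuity of geodesics. Its constant depends on the
dimension alone, and Lipschitz connectedness is part of the conclusion.
The negative result, Theorem~\ref{Thm:example}, exhibits a compact
finite-dimensional space that is Lipschitz $m$-connected for all $m$ and is
not an absolute Lipschitz retract.

We turn to the precise statements. We write $\dim$ for the topological
(covering) dimension, and $\cdim Y$ for the supremum of $\dim K$ over all
compact sets $K \sub Y$. Thus $\cdim Y \le \dim Y$.

\begin{Def} \label{Def:convex}
A metric space $Y$ is \emph{convex} if for all $x,y \in Y$ there is a point
$m(x,y) \in Y$ such that
\[
d(z,m(x,y)) \le \tfrac12 d(z,x) + \tfrac12 d(z,y)
\quad \text{for all $z \in Y$.}
\]
\end{Def}

For complete spaces this is the notion of Takahashi~\cite{T}. It is satisfied
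by convex subsets of normed spaces, by $\CAT(0)$ spaces, and by Busemann
spaces. More generally it holds in every space with a \emph{conical
bicombing}~\cite{DL}, that is, a choice of constant speed geodesics
$\sig_{xy} \colon [0,1] \to Y$ from $x$ to $y$ such that
\begin{equation}
d(\sig_{xy}(t),\sig_{x'y'}(t)) \le (1-t)\,d(x,x') + t\,d(y,y').
\label{eq:conical}
\end{equation}
It also holds in complete simply connected riemannian manifolds without focal
points, which may have regions of positive curvature~\cite{Gu}.

Section~2 contains three lemmas on convex functions. In section~3 we attach
to every convex function of linear growth a point that depends on the
function in a Lipschitz manner (Theorem~\ref{Thm:center}). This yields in
particular a nonlinear substitute for the Steiner point of a convex body.
The extension results are deduced in section~4.

\begin{Thm} \label{Thm:ext}
Let $Y$ be a complete convex metric space with $\cdim Y \le n < \infty$.
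Then $Y$ is an absolute Lipschitz retract with constant $C = 2^{5(n+1)^2}$.
\end{Thm}

For normed spaces the theorem of Kadec and Snobar gives the constant
$\sqrt n$, and already for $\R^n$ this order cannot be improved,
cf.~\cite{BL}. We do not determine the optimal constant in
Theorem~\ref{Thm:ext}. Lang, Pavlovi\'c and Schroeder~\cite{LPS} obtained the
extension property for Hadamard manifolds that are two-dimensional,
homogeneous, or of pinched negative curvature, and for certain singular
spaces. Through the theorem of~\cite{LS}, bounds on the Nagata dimension have
since settled the case of three-dimensional Hadamard manifolds (J{\o}rgensen
and Lang~\cite{JL}) and of $3$-manifolds with a proper metric and a convex
bicombing (Papasoglu and Swenson~\cite{PS}); see~\cite{B} for a survey with
explicit constants. That route cannot lead to Theorem~\ref{Thm:ext}, since
there are finite-dimensional $\CAT(0)$ spaces of infinite Nagata
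dimension~\cite{Ko,St}. For $\CAT(0)$ spaces the dimension hypothesis is also
necessary (Corollary~\ref{Cor:cat0}).

The same method applies to large-scale Lipschitz maps, in the sense
of~\cite{L}, with no assumption on the local dimension. We call $f$
\emph{$(\lam,\eps)$-Lipschitz} if $d(f(x),f(x')) \le \lam\,d(x,x') + \eps$
for all $x,x'$. Asymptotic cones are taken with respect to arbitrary
sequences of basepoints.

\begin{Thm} \label{Thm:large}
Let $Y$ be a complete metric space with a conical bicombing, and suppose that
$\cdim Y_\omega \le n < \infty$ for every asymptotic cone $Y_\omega$ of $Y$.
Then there are constants $C = C(n)$ and $R = R(Y)$ such that every
$(\lam,\eps)$-Lipschitz map from a subset of a metric space $X$ into $Y$ has
a $(C\lam,C\eps + R)$-Lipschitz extension to $X$.
\end{Thm}

By~\cite[Thms.~C and~D]{Kl}, this covers all proper $\CAT(0)$ spaces and
Busemann spaces with cocompact isometry group.

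The counterexample is constructed in section~5. Recall that $Y$ is
\emph{Lipschitz $m$-connected} with constant $c$ if every $\lam$-Lipschitz
map from the unit sphere $S^m \sub \R^{m+1}$ into $Y$ has a $c\lam$-Lipschitz
extension to the unit ball.

\begin{Thm} \label{Thm:example}
There is a compact metric space $Y$ with $\dim Y < \infty$ that is Lipschitz
$m$-connected for all $m \ge 0$, with a constant independent of $m$, and is
not a Lipschitz retract of any normed space containing it. In particular,
$Y$ is not an absolute Lipschitz retract.
\end{Thm}

So the classical characterization of finite-dimensional absolute retracts by
local and global connectivity has no Lipschitz counterpart. One question is
left between Theorems~\ref{Thm:ext} and~\ref{Thm:example}: we do not know
whether every finite-dimensional Lipschitz retract of a Banach space is an
absolute Lipschitz retract.


\section{Convex functions}

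In this section and the next, $Y$ is a non-empty complete convex metric
space, and a map $m$ as in~\ref{Def:convex} is fixed. We denote by $B(x,r)$
the closed ball. A function $f \colon Y \to \R$ is called \emph{convex} if it
is continuous and $f(m(x,y)) \le \frac12 f(x) + \frac12 f(y)$ for all $x,y$.
Constants and distance functions $d(z,\cdot)$ are convex. So are positive
linear combinations of convex functions, and suprema of convex functions
provided they are finite and continuous.

Let $\Delta^N \sub \R^{N+1}$ be the simplex of probability vectors. We say
that $x$ is a \emph{mean} of $x_0,\dots,x_N \in Y$ with weights
$\mu \in \Delta^N$ if
\[
f(x) \le \tsum_i \mu_i f(x_i) \quad \text{for every convex function $f$.}
\]
A mean of means is a mean, with the obvious weights. A mean of points in a
closed ball lies in that ball. Although $m$ need not be continuous, means can
be chosen continuously in the weights. This is a standard subdivision
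argument; the resulting maps play the role of the barycentric simplices
in~\cite{Kl}.

\begin{Lem} \label{Lem:simplex}
For $x_0,\dots,x_N \in Y$ there is a continuous map
$\Phi \colon \Delta^N \to Y$ such that $\Phi(\mu)$ is a mean of
$x_0,\dots,x_N$ with weights $\mu$, for every $\mu \in \Delta^N$.
\end{Lem}

\begin{proof}
The point $m(x,y)$ is at distance at most $\frac12 d(x,y)$ from both $x$ and
$y$. Iterating $m$, we obtain a Lipschitz map on the dyadic rationals in
$[0,1]$ whose value at $t$ is a mean of $x,y$ with weights $(1-t,t)$. By
completeness it extends to $[0,1]$. By induction, means of finitely many
points exist for all weights.

We define $\Phi$ successively on the vertices of the iterated barycentric
subdivisions of $\Delta^N$. The $i$th vertex of $\Delta^N$ is sent to $x_i$.
The barycenter $b_T$ of a simplex $T$ of the $r$th subdivision is sent to a
mean, with equal weights, of the images of the vertices of $T$. Then
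$\Phi(\mu)$ is a mean with weights $\mu$ wherever it is defined.

Let $D_r$ be the largest distance between the images of two vertices of a
simplex of the $r$th subdivision. If $S \sub T$ are such simplices, then
$d(\Phi(v),\Phi(b_T)) \le \frac{N}{N+1}D_r$ for every vertex $v$ of $T$, and
hence $d(\Phi(b_S),\Phi(b_T)) \le \frac{N}{N+1}D_r$. Thus $D_r \to 0$. All
vertices of later subdivisions that lie in $T$ are mapped into
$B(\Phi(v),D_r)$. Two sufficiently close points of $\Delta^N$ lie in
simplices of the $r$th subdivision with a common vertex. It follows that
$\Phi$ is uniformly continuous, and its continuous extension to $\Delta^N$
has the required property.
\end{proof}

\begin{Lem} \label{Lem:homotopy}
Let $K \sub Y$ be compact, $y \in Y$, and $\eps > 0$. There is a continuous
map $H \colon K \times [0,1] \to Y$ such that
\[
f(H(x,t)) \le (1-t)f(x) + t f(y) + \eps \Lip(f)
\]
for all $(x,t) \in K \times [0,1]$ and all convex Lipschitz functions $f$.
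\end{Lem}

\begin{proof}
Choose $x_0,\dots,x_N \in K$ and a partition of unity
$\psi = (\psi_0,\dots,\psi_N)$ on $K$ such that $d(x,x_i) < \eps$ whenever
$\psi_i(x) > 0$. Let $\Phi$ be given by Lemma~\ref{Lem:simplex} for the
points $x_0,\dots,x_N,y$, and put $H(x,t) := \Phi((1-t)\psi(x),t)$.
\end{proof}

The third lemma says that if a supremum of convex functions is almost affine
on a compact set, then a single one of the functions almost attains the
supremum on the whole set.

\begin{Lem} \label{Lem:one}
Let $\cU$ be a family of convex $1$-Lipschitz functions on $Y$ with finite
supremum $G$. Let $K \sub Y$ be compact and $0 \le \del < \del'$. Suppose that
\[
G(x) \ge \tsum_i \mu_i G(x_i) - \del
\]
whenever $x$ is a mean of points $x_i \in K$ with weights $\mu$.
\begin{enumerate}
\item[\rm (i)]
If $\cdim Y \le n$, then $G - u \le (n+1)\del'$ on $K$ for some $u \in \cU$.
\item[\rm (ii)]
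If $K$ has an $\eps$-dense subset with at most $N$ points, then
$G - u \le N\del' + 2\eps$ on $K$ for some $u \in \cU$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $u \in \cU$ the function $G - u$ is nonnegative and $2$-Lipschitz. If $x$
is a mean of points $x_i \in K$ with weights $\mu$, then
\begin{equation}
\tsum_i \mu_i (G-u)(x_i) \le (G-u)(x) + \del. \label{eq:average}
\end{equation}
For~(ii), let $x$ be a mean of the points of the $\eps$-dense set with equal
weights, and choose $u$ with $(G-u)(x) \le \del' - \del$.

To prove~(i), let $\eps > 0$, let $\{x_0,\dots,x_N\}$ be $\eps$-dense in $K$,
and let $\Phi$ be as in Lemma~\ref{Lem:simplex}. The compact set
$\Phi(\Delta^N)$ has dimension at most $n$ and is covered by the open sets
$\{G - u < \eps\}$, $u \in \cU$. Hence it carries a finite partition of unity
$(\psi_j)$ such that at each point at most $n+1$ of the $\psi_j$ are
positive, and such that $G - u_j < \eps$ on $\{\psi_j > 0\}$ for suitable
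$u_j \in \cU$. Define continuous functions on $\Delta^N$ by
\[
a_i(\mu) := \tsum_j \psi_j(\Phi(\mu))\,(G - u_j)(x_i), \qquad i = 0,\dots,N.
\]
By~(\ref{eq:average}), $\sum_i \mu_i a_i(\mu) \le \del + \eps$ for all $\mu$.

We claim that there is a $\mu$ with $a_i(\mu) \le \del + \eps$ for every $i$.
Otherwise the functions $b_i := \max\{0,a_i - \del - \eps\}$ have no common
zero, and by Brouwer's theorem the map $(b_0,\dots,b_N)/\sum_i b_i$ has a
fixed point $\mu \in \Delta^N$. Then $a_i(\mu) > \del + \eps$ whenever
$\mu_i > 0$, which is a contradiction.

For $\mu$ as in the claim, pick $j$ with $\psi_j(\Phi(\mu)) \ge 1/(n+1)$.
Then $G - u_j \le (n+1)(\del + \eps)$ at every $x_i$, and so
$G - u_j \le (n+1)(\del + \eps) + 2\eps$ on $K$. For small $\eps$ this
gives~(i).
\end{proof}


\section{Centers}

Let $\cF$ be the set of all convex Lipschitz functions $F \colon Y \to \R$
such that $F - d(o,\cdot)$ is bounded below for some, and hence every,
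$o \in Y$. We write $\|\cdot\|$ for the supremum norm, which may be infinite.

Even on the real line, the minimum point of a convex function does not depend
on the function in a Lipschitz way, because the function may be very flat
there. We remove the flat directions one at a time. For $F \in \cF$ and
$0 < \gam \le 1$, put
\[
F^\gam(x) := \sup_{y \in Y}\bigl(d(x,y) - \gam^{-1}F(y)\bigr).
\]
This is a penalized version of the farthest distance function that defines
the circumcenter of a set. It is finite, $1$-Lipschitz, convex, and bounded
below by $-\gam^{-1}F(o)$. Hence $F + 4\gam F^\gam \in \cF$.

Given an integer $n \ge 1$, let
\begin{equation}
\eta := \tfrac12 16^{-n}, \qquad \theta := \frac{\eta}{6(n+1)}, \qquad
\gam_k := \theta^{k+1} \quad (k = 0,\dots,n), \label{eq:constants}
\end{equation}
and define
\[
F_0 := F, \qquad F_{k+1} := F_k + 4\gam_k (F_k)^{\gam_k}
\quad (k = 0,\dots,n-1).
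\]
Since $\|F^\gam - (F')^\gam\| \le \gam^{-1}\|F - F'\|$, we have
\begin{equation}
\|F_n - F'_n\| \le 5^n \|F - F'\| \quad \text{for all $F,F' \in \cF$.}
\label{eq:five}
\end{equation}
If $F = \alpha\,d(p,\cdot)$ with $\alpha \ge 1$, then $F^\gam = d(p,\cdot)$
by the triangle inequality. In particular, for $F = d(p,\cdot)$ the function
$F_n$ is a positive multiple of $F$.

The following proposition is the core of the paper. It says that in dimension
$n$ no flat direction is left after $n$ steps.

\begin{Pro} \label{Pro:sharp}
Suppose that $\cdim Y \le n$. Then for all $F \in \cF$ and $a,b \in Y$,
\begin{equation}
\gam_n\,d(a,b) \le F_n(a) + F_n(b) - 2\inf F_n. \label{eq:sharp}
\end{equation}
\end{Pro}

\begin{proof}
Suppose that~(\ref{eq:sharp}) fails. Then $a \ne b$, and after multiplying
$d$ and $F$ by the same constant we may assume that $d(a,b) = 1$. Starting
with a segment from $a$ to $b$, we shall undo the $n$ steps and gain one
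dimension at each of them.

We normalize the functions so that they vanish at $a$:
\[
f_k := F_k - F_k(a), \qquad G_k := (F_k)^{\gam_k} - (F_k)^{\gam_k}(a).
\]
Then $f_{k+1} = f_k + 4\gam_k G_k$. The failure of~(\ref{eq:sharp}) implies
that $f_n > -\gam_n$ on $Y$ and $f_n(b) < \gam_n$. On the ball $B := B(a,2)$
we have $|G_k| \le 2$, and therefore
\begin{equation}
f_k \ge -\gam_n - 8\tsum_{i=k}^{n-1}\gam_i \ge -9\gam_k
\quad \text{on $B$, for $k = 0,\dots,n$.} \label{eq:lower}
\end{equation}

Put $\rho_j := 16^{1-j}$. We claim that for $j = 1,\dots,n+1$ there is a
continuous map $\phi_j \colon [0,1]^j \to Y$ whose image $K_j$ has the
following three properties:
\begin{enumerate}
\item[(a)]
$K_j \sub B(a,2 - \rho_j)$.
\item[(b)]
The images of any two opposite facets of $[0,1]^j$ are at distance at least
$\rho_j$ from each other.
\item[(c)]
$f_{n+1-j} \le 9\gam_{n+1-j}$ on $K_j$.
\end{enumerate}
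For $j = 1$, take the map provided by Lemma~\ref{Lem:simplex} for the points
$a,b$. Now suppose that $\phi_j$ is given, where $j \le n$. Put $k := n - j$
and abbreviate
\[
K := K_j, \quad \rho := \rho_j, \quad \gam := \gam_k, \quad f := f_k,
\quad G := G_k, \quad f^+ := f_{k+1} = f + 4\gam G.
\]
Note that $\gam \le \theta \le \eta/12$ and $\eta \le \rho/32$. By~(c)
and~(\ref{eq:lower}),
\begin{equation}
f^+ \le 9\theta\gam \ \text{ on $K$,} \qquad
f^+ \ge -9\theta\gam \ \text{ on $B$.} \label{eq:plus}
\end{equation}

First we find the new direction. If $x$ is a mean of points $x_i \in K$ with
weights $\mu$, then $x \in B$. So~(\ref{eq:plus}) and the convexity of $f$
give
\[
4\gam G(x) = f^+(x) - f(x) \ge -9\theta\gam - \tsum_i \mu_i f(x_i)
\ge -18\theta\gam + 4\gam\tsum_i \mu_i G(x_i).
\]
For a suitable constant $c_0$, $G$ is the supremum of the functions
\[
u_y := d(y,\cdot) - \gam^{-1}f(y) + c_0, \qquad y \in Y.
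\]
Lemma~\ref{Lem:one}(i), with $\del = \frac92\theta$ and $\del' = 6\theta$,
yields a point $y \in Y$ such that the nonnegative $2$-Lipschitz function
$v := G - u_y$ satisfies
\begin{equation}
v \le \eta \quad \text{on $K$.} \label{eq:v}
\end{equation}
For $x \in K$ it follows that $u_y(x) \ge G(x) - \eta \ge u_x(x) - \eta$,
that is,
\begin{equation}
f(y) \le f(x) + \gam\,(d(x,y) + \eta). \label{eq:fy}
\end{equation}
Consider the convex function
\[
h := f + 4\gam u_y = f^+ - 4\gam v.
\]
On $K$ we have $h \le 9\theta\gam$. Let $x^* \in K$ be a point at maximal
distance $D$ from $y$. By~(b), $D \ge \rho/2$. By~(\ref{eq:fy}),
\begin{equation}
h(y) = h(x^*) + f(y) - f(x^*) - 4\gam D \le \gam\,(9\theta + \eta - 3D).
\label{eq:hy}
\end{equation}

Next we push $K$ towards $y$. Let $t := \rho/(4D) \le \frac12$. Let $H$ be
given by Lemma~\ref{Lem:homotopy}, with $\eps$ so small that
$\eps\max\{1,\Lip(f),\Lip(h)\} \le \gam\eta$. Define
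\[
\phi_{j+1}(q,s) := H(\phi_j(q),st), \qquad q \in [0,1]^j, \ s \in [0,1].
\]
We verify the three properties. Write $x := \phi_j(q)$ and
$p := \phi_{j+1}(q,s)$. Applying~\ref{Lem:homotopy} to $d(x,\cdot)$ we get
\[
d(x,p) \le stD + \gam\eta = s\rho/4 + \gam\eta \le \rho/3.
\]
This proves~(a) for $j+1$, in particular $p \in B$. It also proves~(b) for
the first $j$ pairs of facets. The last pair is separated by $v$. Indeed, if
$s = 0$, then
\[
v(p) \le v(x) + 2\gam\eta \le \tfrac54\eta.
\]
If $s = 1$, then by~(\ref{eq:hy}),
\[
h(p) \le (1-t)h(x) + t\,h(y) + \gam\eta
\le \gam\bigl(9\theta + \tfrac32\eta - \tfrac34\rho\bigr),
\]
and hence, by~(\ref{eq:plus}),
\[
v(p) = \frac{f^+(p) - h(p)}{4\gam}
\ge \tfrac14\bigl(\tfrac34\rho - 18\theta - \tfrac32\eta\bigr)
\ge \tfrac{3}{16}\rho - \tfrac34\eta.
\]
So the images of these two facets are at distance at least
$\frac12(\frac{3}{16}\rho - 2\eta) \ge \rho/16$. Finally, we have
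$f(x) = f^+(x) - 4\gam G(x) \le (9\theta + 8)\gam$, and~(\ref{eq:fy}) gives
\[
f(p) \le f(x) + st\gam\,(D + \eta) + \gam\eta
\le \gam\bigl(9\theta + 8 + \tfrac14 + \tfrac32\eta\bigr) \le 9\gam.
\]
This is~(c) for $j+1$, and the claim is proved.

Since $\dim K_{n+1} \le n$, the set $K_{n+1}$ has a finite open covering of
multiplicity at most $n+1$ by sets of diameter less than $\rho_{n+1}$. Its
preimage is an open covering of $[0,1]^{n+1}$ of multiplicity at most $n+1$,
and by~(b) none of its members meets two opposite facets. This contradicts
Lebesgue's covering theorem, cf.~\cite[Chapt.~IV]{HW}.
\end{proof}

\begin{Thm} \label{Thm:center}
Let $Y$ be a complete convex metric space with $\cdim Y \le n$, $n \ge 1$.
There is a map $c \colon \cF \to Y$ such that $c(d(p,\cdot)) = p$ for all
$p \in Y$ and
\[
d(c(F),c(F')) \le 2^{5(n+1)^2}\|F - F'\| \quad \text{for all $F,F' \in \cF$.}
\]
\end{Thm}

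\begin{proof}
By~(\ref{eq:sharp}), every minimizing sequence for $F_n$ is a Cauchy
sequence. Hence $F_n$ has a unique minimum point, which we call $c(F)$. If
$F = d(p,\cdot)$, this point is $p$. Let $a := c(F)$ and $b := c(F')$. Adding
the inequalities~(\ref{eq:sharp}) for $F$ and for $F'$ and
using~(\ref{eq:five}), we obtain
\[
2\gam_n\,d(a,b) \le F_n(b) - F_n(a) + F'_n(a) - F'_n(b)
\le 2 \cdot 5^n\|F - F'\|.
\]
It remains to note that
$5^n/\gam_n = 5^n(12(n+1)16^n)^{n+1} \le 2^{5(n+1)^2}$.
\end{proof}

The definition of $c(F)$ refers only to $F$, $n$, and the metric, and not to
$m$. So $c$ commutes with isometries. We mention two special cases. For a
probability measure $\nu$ with finite support, the point
$c(\int d(y,\cdot)\,d\nu(y))$ is a barycenter that is Lipschitz with respect
to the Kantorovich distance. For a non-empty bounded closed set $A$ with
convex distance function, such as a convex set in a Busemann space, the point
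$c(d(A,\cdot))$ is Lipschitz with respect to the Hausdorff distance. It
belongs to $A$, because $\Lip(F_n - F) \le 4\sum_k \gam_k < 1$. In normed
spaces such Steiner-type points were constructed by Shvartsman~\cite{Sh}. In
Busemann spaces, Ivanshin~\cite{I} found Lipschitz selections for convex
hulls of boundedly many points.


\section{Lipschitz extensions}

Let $Z$ be a non-empty subset of a metric space $X$, and let
$f \colon Z \to Y$ be a $(\lam,\eps)$-Lipschitz map into a complete convex
space. As usual in extension problems, we record the constraints on the image
of a point $x \in X$ in the function
\[
F^{(x)}(y) := \sup_{z \in Z}\bigl(d(y,f(z)) - \lam\,d(x,z)\bigr),
\qquad y \in Y.
\]
By the triangle inequality,
\begin{equation}
d(f(x),\cdot) \le F^{(x)} \le d(f(x),\cdot) + \eps
\quad \text{for $x \in Z$,} \label{eq:onz}
\end{equation}
and $F^{(x)} \le F^{(x')} + \lam\,d(x,x')$ for $x,x' \in X$. So every
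$F^{(x)}$ is finite and belongs to $\cF$, and
\begin{equation}
\|F^{(x)} - F^{(x')}\| \le \lam\,d(x,x'). \label{eq:fx}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm:ext}.]
If $n = 0$, then $Y$ has at most one point, since it is path connected.
Otherwise let $\eps = 0$ and put $\bar f(x) := c(F^{(x)})$.
By~(\ref{eq:onz}), (\ref{eq:fx}) and Theorem~\ref{Thm:center}, $\bar f$
extends $f$ and is $2^{5(n+1)^2}\lam$-Lipschitz.
\end{proof}

\begin{Cor} \label{Cor:cat0}
A complete $\CAT(0)$ space $Y$ is an absolute Lipschitz retract if and only
if $\dim Y < \infty$.
\end{Cor}

\begin{proof}
One implication is contained in Theorem~\ref{Thm:ext}. Conversely, let $Y$ be
an absolute Lipschitz retract with constant $C$, and suppose that
$\dim Y \ge N$. By a theorem of Lytchak~\cite{Ly}, $\cdim Y = \dim Y$. Hence,
by~\cite[Thm.~A]{Kl}, for every $\eps > 0$ some non-empty open subset of
$\R^N$ admits a $(1+\eps)$-bi-Lipschitz embedding into $Y$. So some
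ultralimit of rescaled copies of $Y$ contains $\R^N$ isometrically. As the
ultralimit is $\CAT(0)$, it retracts onto $\R^N$ by a $1$-Lipschitz map. The
extension property with constant $C$ for finite spaces $X$ passes to the
ultralimit and thus to $\R^N$, where it then holds for all $X$ by
compactness. The best constant for $\R^N$ tends to infinity with $N$,
cf.~\cite{BL}. So $N$ is bounded in terms of $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:large}.]
We may assume that $n \ge 1$. Put $m(x,y) := \sig_{xy}(\frac12)$, and let
$\cF_\sig$ be the set of all $F \in \cF$ such that
\[
F(\sig_{xy}(t)) \le (1-t)F(x) + tF(y) \quad \text{for all $x,y,t$.}
\]
This inequality holds for distance functions, and it is preserved under
suprema, positive linear combinations and the addition of constants. So
$F^{(x)} \in \cF_\sig$.

We repeat the proof of Proposition~\ref{Pro:sharp} for $F \in \cF_\sig$, with
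two changes. First, we take $\phi_1 := \sig_{ab}$ and
$H(x,t) := \sig_{xy}(t)$. Then the inequality of Lemma~\ref{Lem:homotopy}
holds, even with $\eps = 0$, for all functions to which it was applied.
By~(\ref{eq:conical}), each $\phi_j$ is now $1$-Lipschitz in each variable.
Hence $K_j$ has an $(\eta/4)$-dense subset with at most $N$ points, where $N$
depends only on $n$. Second, we put $\theta := \eta/(12N)$
in~(\ref{eq:constants}). Then~(\ref{eq:v}) follows from
Lemma~\ref{Lem:one}(ii) in place of~\ref{Lem:one}(i). The remaining estimates
used only that $\theta \le \eta/12$. So the claim in that proof now holds
with no assumption on the dimension.

Undoing the normalization, we see that if~(\ref{eq:sharp}) fails for some
$F \in \cF_\sig$ and some pair with $d(a,b) = r$, then there is a map
$[0,1]^{n+1} \to Y$ that is $r$-Lipschitz in each variable and sends opposite
facets to sets at distance at least $16^{-n}r$. If this happened for
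arbitrarily large $r$, we would obtain a Lipschitz map from $[0,1]^{n+1}$
into an asymptotic cone that sends opposite facets to disjoint sets. By
Lebesgue's covering theorem its image would have dimension greater than $n$.
Hence there is an $R_0$ such that~(\ref{eq:sharp}) holds whenever
$F \in \cF_\sig$ and $d(a,b) \ge R_0$.

For $F \in \cF_\sig$ choose a point $c(F)$ with
$F_n(c(F)) \le \inf F_n + \gam_n$, taking $c(d(p,\cdot)) = p$.
By~(\ref{eq:five}),
$F_n(c(F')) \le \inf F_n + \gam_n + 2 \cdot 5^n\|F - F'\|$. Therefore
\[
d(c(F),c(F')) \le C\|F - F'\| + R, \qquad
C := 2 \cdot 5^n/\gam_n, \quad R := R_0 + 2.
\]
For $x \in Z$, replace $F^{(x)}$ by $d(f(x),\cdot)$. By~(\ref{eq:onz}), this
increases the bound in~(\ref{eq:fx}) by at most $\eps$. Then
$x \mapsto c(F^{(x)})$ is the required extension.
\end{proof}


\section{Lipschitz connected spaces}

It remains to prove Theorem~\ref{Thm:example}. Floyd and
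Richardson~\cite{FR} constructed a finite contractible simplicial complex $Q$
on which the alternating group $A_5$ acts simplicially with no point fixed by
the whole group. We twist $Q$ over graphs of large girth and take a cone.
Cones over such graphs also appear in~\cite{Ko}, and a similar use of random
twisting to exclude Lipschitz sections was made by Schwartz and
Tur~\cite{ST}.

We realize $Q$ as a subcomplex of a regular euclidean simplex of diameter $1$
and equip it with the induced metric, so that $A_5$ acts by isometries. Since
$Q$ is contractible, it is a retract of the simplex, and by relative
simplicial approximation~\cite{Z} the retraction can be chosen piecewise
linear. Thus $Q$ is an absolute Lipschitz retract, with some constant $C_0$.
By compactness,
\[
\del := \min_{q \in Q}\,\max_{g \in A_5} d(q,gq) > 0.
\]

\begin{Lem} \label{Lem:graph}
There are finite connected oriented graphs $\Gamma$ of arbitrarily large
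girth, with edge labels $g_e \in A_5$, that have the following property. For
every map $q$ from the vertex set $V$ of $\Gamma$ to $Q$ there is an edge
$e = (v,w)$ with $d(g_e q(v),q(w)) \ge \del/4$.
\end{Lem}

\begin{proof}
Let $P \sub Q$ be a finite $(\del/8)$-dense set, and choose an integer
$D \ge 3$ with $|P|\,(59/60)^{D/2} < 1$. There are finite connected
$D$-regular graphs of arbitrarily large girth~\cite{ES}. Orient such a graph,
and choose the labels independently and uniformly at random. For
$p,p' \in Q$, at least one of the $60$ elements $g \in A_5$ satisfies
$d(gp,p') \ge \del/2$. Hence the probability that some $q \colon V \to P$
satisfies $d(g_e q(v),q(w)) < \del/2$ for all edges is at most
$|P|^{|V|}(59/60)^{D|V|/2} < 1$. Fix labels for which there is no such map.
The assertion follows by approximating $q \colon V \to Q$ by a map into $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:example}.]
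For every integer $k \ge 1$, let $\Gamma_k$ be a graph as in
Lemma~\ref{Lem:graph} with girth at least $10k^2$. We give its edges length
$1/k$, so that every cycle has length at least $10k$. Let $E_k \to \Gamma_k$
be the flat bundle whose fiber over each vertex is a copy of $Q$ and whose
parallel transport along an edge $e$ is $g_e$. For $x,x' \in E_k$ put
\[
d_k(x,x') := \inf_\alpha\bigl(\operatorname{length}(\alpha)
+ d(\Pi_\alpha x,x')\bigr),
\]
where $\alpha$ runs over the paths in $\Gamma_k$ between the projections of
$x$ and $x'$, and $\Pi_\alpha$ denotes the parallel transport. Every closed
ball $T$ of radius $k$ in $\Gamma_k$ is a tree. A path between two points of
$T$ that is not homotopic into $T$, relative to its endpoints, has length at
least $8k > 2k + 1$. Hence the part of $(E_k,d_k)$ over $T$ is isometric to
$T \times Q$ with the sum metric. Since trees are absolute Lipschitz retracts
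with constant $1$, this part is an absolute Lipschitz retract with constant
$1 + C_0$.

Let $E$ be the disjoint union of all $E_k$, with the metric $d_E$ that equals
$\min\{d_k/k,1\}$ on $E_k$ and equals $1$ between different $E_k$. For
$x \in E$ put $\iota(x) := (d_E(x,\cdot),1) \in \ell^\infty(E) \times \R$,
where the product carries the maximum norm. For $0 \le t \le t'$,
\begin{equation}
\max\{t' - t,\,t'd_E(x,x')\} \le \|t\iota(x) - t'\iota(x')\|
\le t' - t + t\,d_E(x,x'). \label{eq:cone}
\end{equation}
Define
\[
Y := \{t\iota(x) :\, k \ge 1,\ x \in E_k,\ 0 \le t \le 2^{-k}\}.
\]
This is a union of compact polyhedra shrinking to the origin. So $Y$ is
compact, and $\dim Y \le \dim Q + 2$ by the countable sum theorem.

We show that $Y$ is Lipschitz $m$-connected. Let $f \colon S^m \to Y$ be
$\lam$-Lipschitz, and let $\tau := \max\|f\|$. If $\tau \le 4\lam$, then
$s\xi \mapsto s f(\xi)$, for $s \in [0,1]$ and $\xi \in S^m$, is a
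$5\lam$-Lipschitz extension. Suppose that $\tau > 4\lam$, and write
$f(\xi) = t(\xi)\iota(x(\xi))$. By~(\ref{eq:cone}), the function $t$ is
$\lam$-Lipschitz with values in $[\tau/2,\tau]$, the map $x \colon S^m \to E$
is $(2\lam/\tau)$-Lipschitz, and its image lies in a ball of radius
$2\lam/\tau < \frac12$. So the image lies in a single $E_k$, over a ball of
radius $k$ in $\Gamma_k$, and $d_E = d_k/k$ on it. Therefore $x$ has a
$(2(1+C_0)\lam/\tau)$-Lipschitz extension $\bar x$ to the unit ball, with
values in $(E_k,d_E)$. Extend $t$ to a $\lam$-Lipschitz function $\bar t$
with values in $[\tau/2,\tau]$. By~(\ref{eq:cone}), $\bar t\,\iota(\bar x)$
is a $(3 + 2C_0)\lam$-Lipschitz extension of $f$ with values in $Y$.

Finally, suppose that $Y$ lies isometrically in a normed space and that $r$
is an $L$-Lipschitz retraction of that space onto $Y$. Let $k > 2L \ge 2$ and
$\tau := 2^{-k}$. Fix an orbit of $A_5$ in $Q$. For a vertex $v$ of
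$\Gamma_k$, let $O_v$ be the copy of this orbit in the fiber over $v$, and
let $b(v)$ be the average, in the normed space, of the points
$\tau\iota(x) \in Y$ with $x \in O_v$. Parallel transport along an edge
$(v,w)$ maps $O_v$ bijectively onto $O_w$. Hence
\[
\|b(v) - \tau\iota(x)\| \le \tau/k \quad \text{for $x \in O_v$,} \qquad
\|b(v) - b(w)\| \le \tau/k^2.
\]
Write $r(b(v)) = t_v\iota(x_v)$. The first inequality and~(\ref{eq:cone})
show that $t_v \ge \tau/2$, that $x_v \in E_k$, and that $d_k(x_v,x) \le L$
for $x \in O_v$. The second then gives $d_k(x_v,x_w) \le 2L/k$.

Let $q(v) \in Q$ be obtained by transporting $x_v$ to the fiber over $v$
along the shortest path. For an edge $e = (v,w)$, this edge and the two paths
used for $v$ and $w$ lie in the ball $T$ of radius $k$ about $v$, over which
$E_k$ is the product $T \times Q$. It follows that
\[
d(g_e q(v),q(w)) \le d_k(x_v,x_w) \le 2L/k
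\]
for all edges. For large $k$ this contradicts Lemma~\ref{Lem:graph}.
\end{proof}


\end{document}
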